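\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{cons}[equation]{Construction}
\numberwithin{equation}{section}

\begin{document}

\title{$E_{\infty}$ Genera of Large Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an $E_{\infty}$ ring spectrum whose $2$-primary Morava
$K$-theory is nonzero at every height.  Every map of $E_{\infty}$ ring
spectra $MU\to R$ is injective on homotopy groups.  Versions of this
statement hold for $E_{n}$ ring spectra and at odd primes.  The only
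ring automorphisms of $MU$ that are $E_{n}$ for all $n$ are the
identity and complex conjugation.
\end{abstract}

\maketitle

\section{Introduction}

A genus is usually useful because it forgets something.  The Todd
genus records one number and an elliptic genus records a few.  The
Quillen map $MU\to BP$ discards most of the generators of the complex
cobordism ring while keeping every chromatic height.  The spectrum $MU$
is an $E_{\infty}$ ring spectrum, and one would like to know how much a
genus can forget while still respecting this structure.

Chadwick and Mandell \cite{CM} asked which genera are represented by
maps of $E_{n}$ ring spectra.  They proved that for $n=2$ all of them
are, provided that the target is an $E_{2}$ ring spectrum with homotopy
in even degrees.  Basterra and Mandell \cite{BM} constructed an $E_{4}$
map $MU\to BP$.  At small heights, even an $E_{\infty}$ genus can have
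a large kernel: the elliptic genus $MU\to tmf_{1}(3)$ is an example
\cite{SengerLevel}.

In the other direction, Johnson and Noel \cite{JN} showed at small
primes that $p$-typical orientations are incompatible with power
operations; see \cite{CL,Atyp} for later work on this.  Lawson
\cite{Lawson} and Senger \cite{Senger} showed that there is no
$E_{2p+3}$ map $MU\to BP$.  These obstructions are specific to
$p$-typical orientations, or to $BP$ and its truncations.  They leave
open the possibility that some other simplification of $MU$ is highly
commutative and still sees every height.

We show that at the prime $2$ there is no such simplification.  Say
that a ring spectrum $R$ has \emph{infinite height} at $p$ if
$K(h)_{*}R\neq 0$ for all $h\geq 1$.  Examples are $MU$, $BP$, and the
product of the Lubin-Tate spectra of all heights.  In the following
theorems nothing else is assumed about $R$.

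\begin{thm}\label{thmMU}
Let $M$ be a closed stably almost complex manifold that does not
bound.  There is an $n$ such that no map of $E_{n}$ ring spectra
$MU\to R$, with $R$ of infinite height at $2$, sends $[M]$ to zero.
In particular, every map of $E_{\infty}$ ring spectra $MU\to R$ with
$R$ of infinite height at $2$ is injective on homotopy groups.
\end{thm}

\begin{thm}\label{thmMSO}
Let $M$ be a closed oriented manifold with a nonzero Pontryagin number.
There is an $n$ such that no map of $E_{n}$ ring spectra $MSO\to R$,
with $R$ of infinite height at $3$, sends $[M]$ to zero.
\end{thm}

Both are cases of a result that holds at every prime and uses only one
height.  Write $s_{j}$ for the sum of the $j$-th powers of the Chern
roots.

\begin{thm}\label{thmGen}
Let $p$ be a prime, let $N\geq 1$, and let $h\geq 2N^{2}p^{2N}$.  Let
$M$ be a closed stably almost complex manifold of dimension at most
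$2N$ with a nonzero Chern number $s_{j_{1}}\dotsm s_{j_{r}}[M]$ in which
every $j_{i}$ is divisible by $p-1$.  There is an $n$ such that
$K(h)_{*}R=0$ whenever a map of $E_{n}$ ring spectra $MU\to R$ sends
$[M]$ to zero.
\end{thm}

Some condition on $M$ is needed at odd primes, since $MU\to MSO$ is an
$E_{\infty}$ map whose target has infinite height there.  For $p=3$
this map shows that the condition is sharp.  For $M$ of dimension zero
and $E_{\infty}$ maps, the statement is the theorem of Mathew, Naumann,
and Noel \cite{MNN} that settled May's nilpotence conjecture.  The
method also bounds the height of a genus in terms of its number of
parameters.

\begin{cor}\label{corParam}
Let $MU\to R$ be a map of $E_{\infty}$ ring spectra.  If the image of
$\pi_{*}MU\otimes\bQ$ lies in a commutative subalgebra of
$\pi_{*}R\otimes\bQ$ with fewer than $N$ generators, then
$K(h)_{*}R=0$ for $h\geq 2N^{2}p^{2N}$.
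\end{cor}

Our last application concerns self-maps.  Chadwick and Mandell
\cite{CM} found a ring map $MU\to MU$ that is not $E_{4}$.  Carmeli and
Luecke \cite{CL} showed that only the identity preserves both the
$E_{\infty}$ structure and their chosen lifts of Frobenius.  Define
$g_{j}\in\pi_{2j}MU\otimes\bQ$ by writing the exponential of the
universal formal group law as
\[
z\cdot\exp(g_{1}z+g_{2}z^{2}+\dotsb).
\]
Then $\pi_{*}MU\otimes\bQ=\bQ[g_{1},g_{2},\dotsc]$.

\begin{thm}\label{thmSelf}
Let $\phi\colon MU\to MU$ be a map of ring spectra that lifts to a map
of $E_{n}$ ring spectra for every $n$.  Then there are integers
$\lambda_{j}$ with $\phi(g_{j})=\lambda_{j}g_{j}$ for all $j$.  If
$\phi$ is an equivalence, then it is the identity or complex
conjugation.
\end{thm}

All of these results come from an algebraic independence theorem.  The
chromatic Nullstellensatz of Burklund, Schlank, and Yuan \cite{BSY}
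reduces them to statements about $E_{\infty}$ maps $MU\to E$, where $E$
is a Lubin-Tate spectrum of height $h$.  The $p$-torsion points of the
formal group of $E$ form a vector space $V\cong\bF_{p}^{h}$, and each
subspace $H\subset V$ gives a power operation $c\mapsto c(H)$
(Construction~\ref{consOp}).  For $j\geq 1$, we call
$c\in\pi_{2j}E\otimes\bQ$ an \emph{Eisenstein class} if
\begin{equation}\label{eqEis}
c(H)-c=\sum_{L\subset H}\bigl(c(L)-c\bigr)
\end{equation}
for every $H$, where $L$ runs over the lines in $H$.  The classical
Eisenstein series satisfy this relation as functions of a lattice.
Their connection with $E_{\infty}$ orientations is familiar from the
work of Ando, Hopkins, and Rezk \cite{AHR}.  The first assertion of the
next theorem is the logarithm of Ando's criterion \cite{Ando,AHS}.

\begin{thm}\label{thmEis}
Let $f\colon MU\to E$ be a map of $E_{\infty}$ ring spectra.  Each
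$f(g_{j})$ is an Eisenstein class.  It is nonzero if $p-1$ divides $j$
and $j<p^{h}$.
\end{thm}

\begin{thm}\label{thmInd}
Let $h\geq 2N^{2}p^{2N}$, and let $c_{1},\dotsc,c_{N}$ be Eisenstein
classes in $\pi_{*}E\otimes\bQ$.  If they are linearly independent
over $\bQ_{p}$, then they are algebraically independent over
$\bQ_{p}$.
\end{thm}

Thus an identity such as $E_{8}=E_{4}^{2}$ has no analogue at large
heights.  The idea of the proof is as follows.  Differentiating a
polynomial relation and using~\eqref{eqEis} gives, for each $H$, a
linear dependence among the differentials of the $c_{i}(L)$ with
$L\subset H$.  In characteristic zero, so many dependences force the
differentials involved into a space of dimension independent of $h$.
This is a phenomenon of Sylvester-Gallai type.  We establish it by the
method of isotropic position, introduced by Forster \cite{Forster} and
applied to arrangements of subspaces by Dvir and Hu \cite{DH}; see also
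\cite{BDWY}.  On the other hand, ramification forces the dimension to
grow with $h$, by an argument of the kind used to bound essential
dimension \cite{RY}.

The proof gives no estimate for $n$.  We do not expect the bound on $h$
to be sharp.

\subsection*{Conventions}
We work in the $\infty$-categories of $E_{n}$ ring spectra
\cite{Lurie}.  A ``map of ring spectra'' is a multiplicative map in the
stable category.  We use the same letter for a map and for its effect
on rational homotopy groups.  Morava $K$-theories and Lubin-Tate
spectra are taken at the prime $p$, and $h\geq 1$ is always the height.

\section{Power Operations for Lubin-Tate Spectra}\label{secLT}

This section collects the facts about Lubin-Tate spectra used later.
All of them are known or are routine consequences of known results.
For an algebraically closed field $k$ of characteristic $p$, let
$E=E_{h}(k)$ be the Lubin-Tate $E_{\infty}$ ring spectrum of a formal
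group of height $h$ over $k$.

\begin{thm}[Burklund-Schlank-Yuan \cite{BSY}]\label{thmNull}
If $R$ is an $E_{\infty}$ ring spectrum with $K(h)_{*}R\neq 0$, then
there is a map of $E_{\infty}$ ring spectra $R\to E_{h}(k)$ for some
algebraically closed field $k$.
\end{thm}

Let $\oO=\pi_{0}E=W(k)[[u_{1},\dotsc,u_{h-1}]]$, let $K$ be its field
of fractions, and let $\Gamma=\Gal(\Kb/K)$.  The formal group $G$ of
$E$ is the universal deformation of its special fiber.  Its $p$-power
torsion points over $\Kb$ form a group $T\cong(\bQ_{p}/\bZ_{p})^{h}$.
We put $V=T[p]$ and refer to the dimension of a subspace of $V$ as its
rank.  For a finite subgroup $A\subset T$, let $D_{A}\subset\Kb$ be the
$\oO$-algebra generated by the coordinates of the points of $A$.  It is
a complete local domain, finite over $\oO$, with residue field $k$.

\begin{thm}[Drinfeld {\cite[\S4]{Drinfeld}}, see also
\cite{Strickland}]\label{thmDr}
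The ring $D_{V}$ is a regular local ring of dimension $h$.  Its field of
fractions $K_{V}$ is a Galois extension of $K$ with group $GL(V)$.
\end{thm}

In particular, $\Gamma$ acts transitively on the nonzero elements of
$V$ and on the subspaces of any given rank.

\begin{cons}\label{consOp}
Let $A\subset T$ be a subgroup of order $p^{r}$.  The quotient $G/A$ is
a deformation over $D_{A}$.  By the Lubin-Tate theorem, there is a
unique pair consisting of a local homomorphism
$\psi_{A}\colon\oO\to D_{A}$ inducing the $p^{r}$-th power map on $k$
and an isogeny
\[
q_{A}\colon G\longrightarrow\psi_{A}^{*}G
\]
with kernel $A$ that reduces to the $r$-fold relative Frobenius
\cite{AHS,Strickland}.

The ring $D_{A}$ is integral over $\psi_{A}(\oO)$.  Indeed,
$\psi_{T[p^{r}]}$ maps $\oO$ isomorphically onto $\oO$, and it takes
values in a finite extension of $\psi_{A}(\oO)$ because $G/T[p^{r}]$ is
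a quotient of $\psi_{A}^{*}G$ by a finite subgroup.  Comparing
dimensions, we see that $\psi_{A}$ is injective, so it extends to $K$.

Fix a unit $u\in\pi_{2}E$, that is, a generator of the cotangent space
of $G$.  Define $\chi_{A}\in D_{A}$ by
$q_{A}^{*}(\psi_{A}^{*}u)=\chi_{A}u$.  It is a unit multiple of the
product of the coordinates of the nonzero points of $A$.  We identify
$au^{j}\in K[u^{\pm 1}]$ with the element $a\in K$ taken \emph{in
weight $j$}, and for such an element we put
\[
a(A)=\chi_{A}^{j}\,\psi_{A}(a)\in\Kb .
\]
\end{cons}

The operation $a\mapsto a(A)$ is injective and $\bQ_{p}$-linear in each
weight, and it is multiplicative.

\begin{prop}\label{propOp}
Let $a\in K$ have weight $j$.
\begin{enumerate}
\item For $\sigma\in\Gamma$, we have $\sigma(a(A))=a(\sigma A)$.
\item Let $\tilde\psi\colon\Kb\to\Kb$ extend $\psi_{A}$.  There is an
isomorphism $\theta\colon T\to T/A$, independent of $a$, such that
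$a(B)=\chi_{A}^{j}\,\tilde\psi(a(A'))$ whenever $B/A=\theta(A')$.
\end{enumerate}
\end{prop}

\begin{proof}
Part~(i) follows from uniqueness in Construction~\ref{consOp}.
For~(ii), $\tilde\psi$ identifies $T$ with the torsion of
$\psi_{A}^{*}G$, and $q_{A}$ identifies the latter with $T/A$.  This
defines $\theta$.  The isogeny $\tilde\psi^{*}(q_{A'})\circ q_{A}$ has
kernel $B$ and reduces to a power of Frobenius.  Uniqueness gives
$\psi_{B}=\tilde\psi\psi_{A'}$ and
$\chi_{B}=\chi_{A}\tilde\psi(\chi_{A'})$.
\end{proof}

\begin{prop}\label{propConst}
Let $h\geq 2$ and let $a\in K$ be nonzero of weight $j$.  If $a(L)$ is
the same for all lines $L\subset V$, then $j=0$.  If $a(L)=a$ for all
$L$, then also $a\in\bQ_{p}$.
\end{prop}

\begin{proof}
Let $w$ be an extension to $\Kb$ of the valuation of $K$ at the prime
$(p)\subset\oO$, and let $\mathfrak{p}$ be its center on $D_{V}$.  The
formal group has height one over the field of fractions of $\oO/p$.  So
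the points of $V$ that vanish modulo $\mathfrak{p}$ form a line
$L_{0}$.  We have $w(\chi_{L_{0}})>0$, and $w(\chi_{L})=0$ for the other
lines.

Since $D_{V}$ is integral over $\psi_{L}(\oO)$, the prime
$\psi_{L}^{-1}(\mathfrak{p})$ has height one and so equals $(p)$.
Hence $w(\psi_{L}(a))=w(a)$ and $w(a(L))=w(a)+jw(\chi_{L})$.  The first
assertion follows.

Modulo $\mathfrak{p}$, the subgroup $L_{0}$ is the kernel of Frobenius,
so $\psi_{L_{0}}(b)\equiv b^{p}$ for $b\in\oO$.  An element of
$\oO_{(p)}$ fixed by $\psi_{L_{0}}$ is therefore congruent to an
integer modulo $p$.  Subtracting this integer, dividing by $p$, and
repeating shows that the element lies in $\bZ_{p}$.  Applying this to
$p^{-w(a)}a$, where $w(p)=1$, proves the second assertion.
\end{proof}

A map of ring spectra $f\colon MU\to E$ determines a coordinate $x$ on
$G$ whose differential at the origin is $u$.

\begin{thm}[Ando \cite{Ando}, Ando-Hopkins-Strickland
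\cite{AHS}]\label{thmAndo}
If $f$ is a map of $E_{\infty}$ ring spectra, then for every finite
subgroup $A\subset T$, the function $q_{A}^{*}(\psi_{A}^{*}x)$ is a
constant multiple of $Q\mapsto\prod_{\alpha\in A}x(\alpha+Q)$.
\end{thm}

\section{Proof of Theorem~\ref{thmEis}}

Let $x$ be the coordinate determined by $f$, and write
$c_{j}=f(g_{j})$, regarded as an element of $K$ of weight $j$.  Let $z$
be the logarithm of $G$ with differential $u$.  By the definition of
$g_{j}$, we have $x=z\exp(\sum c_{j}z^{j})$.  Since
$q_{A}^{*}(\psi_{A}^{*}z)=\chi_{A}z$, it follows that
\[
q_{A}^{*}(\psi_{A}^{*}x)=\chi_{A}z\exp\Bigl(\sum_{j}c_{j}(A)z^{j}\Bigr).
\]
Taking logarithms in Theorem~\ref{thmAndo} gives the identity
\begin{equation}\label{eqLog}
\sum_{j}\bigl(c_{j}(A)-c_{j}\bigr)z(Q)^{j}
=\sum_{0\neq\alpha\in A}\log\frac{x(\alpha+Q)}{x(\alpha)}
\end{equation}
of formal power series over $\Kb$.  Each nonzero element of a subspace
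$H\subset V$ lies on exactly one line of $H$, so $c_{j}$
satisfies~\eqref{eqEis}.

Now suppose that $p-1$ divides $j$ and that $j<p^{h}$.  We show that
$c_{j}(L)\neq c_{j}$ for a line $L$, which implies $c_{j}\neq 0$.
Choose a $p$-typical coordinate $t$ on $G$ with differential $u$.  Then
$t([\zeta]Q)=\zeta t(Q)$ for $\zeta\in\mu_{p-1}$, and $t/z$ is a power
series in $z^{p-1}$.  For variable points $P$ and $Q$, put $y=t(P)$ and
$t=t(Q)$, and write
\[
\frac{x(P+Q)}{x(P)}=1+\frac{t}{y}\,e(y,t),\qquad
\log\frac{x(P+Q)}{x(P)}=\sum_{i\geq 1}\frac{e_{i}(y)}{i\,y^{i}}\,t^{i}.
\]
Here $e\in\oO[[y,t]]$ and $e(0,0)=1$.  Substituting $t=y\tau$ and
applying $\tau\,d/d\tau$ shows that $e_{i}\in\oO[[y]]$ and
$e_{i}(0)=(-1)^{i-1}$.  In particular
\[
\bar e_{i}(y)=\sum_{\zeta\in\mu_{p-1}}e_{i}(\zeta y)
\]
is a unit of $\oO[[y]]$.

Let $\alpha$ generate $L$, and now put $y=t(\alpha)$.  The nonzero
points of $L$ are the $[\zeta]\alpha$.  Let $r_{i}\in K$ be the
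coefficient of $z^{j}$ in $t^{i}$.  It vanishes unless $i\leq j$ and
$p-1$ divides $i$, and $r_{j}=1$.  From~\eqref{eqLog} we get
\[
y^{j}\bigl(c_{j}(L)-c_{j}\bigr)
=\sum_{i=1}^{j}\frac{r_{i}}{i}\,y^{j-i}\,\bar e_{i}(y).
\]
By Theorem~\ref{thmDr}, $y$ has degree $p^{h}-1$ over $K$.  So $\oO[y]$
is a free $\oO$-module, and its reduction modulo the maximal ideal of
$\oO$ is $k[y]/(y^{p^{h}-1})$.  Since $j<p^{h}$, the elements
$y^{j-i}\bar e_{i}(y)$ for $1\leq i\leq j$ are linearly independent in
this reduction, and hence over $K$.  As $r_{j}\neq 0$, the sum is
nonzero.  This completes the proof of Theorem~\ref{thmEis}.

\section{Proof of Theorem~\ref{thmInd}}\label{secInd}

The argument uses two lemmas that make no reference to power
operations.  We state them here and prove them in
Section~\ref{secProofs}.  Throughout, $L$ runs over the lines in $V$.

\begin{lem}\label{lemSG}
Let $\Omega$ be a finite dimensional $\Kb$-vector space with a
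semilinear action of $\Gamma$.  Let $\Omega_{L}\subset\Omega$ be
subspaces of dimension at most $N$ with
$\sigma\Omega_{L}=\Omega_{\sigma L}$.  Let $2\leq r\leq h$, and let
$m=(p^{r}-1)/(p-1)$.  There is a $\Gamma$-stable subspace
$\Omega'\subset\Omega$ of dimension at most $m^{2}N^{2}$ such that, for
every $H\subset V$ of rank $r$, the images in $\Omega/\Omega'$ of the
$\Omega_{L}$ with $L\subset H$ form a direct sum.
\end{lem}

\begin{lem}\label{lemTr}
Let $h\geq 3$, and let $y_{L}\in K_{V}$ be elements with
$\sigma y_{L}=y_{\sigma L}$ for $\sigma\in\Gamma$.  If the $y_{L}$ are
not all equal, then they generate a field of transcendence degree at
least $\lfloor h/2\rfloor-1$ over $\bQ_{p}$.
\end{lem}

Fix linearly independent Eisenstein classes $c_{1},\dotsc,c_{N}$ of
weights $j_{1},\dotsc,j_{N}$, and assume $h\geq 2N^{2}p^{2N}$.  A
nonzero element of positive degree in a graded domain is transcendental
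over $\bQ_{p}$, so we may assume $N\geq 2$.  Write $c\in K^{N}$ for the
vector $(c_{i})$ and $c(A)\in\Kb^{N}$ for the vector $(c_{i}(A))$.  The
first step is to strengthen the hypothesis of linear independence.

\begin{prop}\label{propSpan}
The points $c(L)$ do not lie in an affine hyperplane of $\Kb^{N}$.
\end{prop}

\begin{proof}
For a nonzero subspace $H\subset V$, let $W_{H}\subset\Kb^{N}$ be the
span of the differences $c(L)-c(L')$ with $L,L'\subset H$.  Put
$W=W_{V}$.  We must show that $W=\Kb^{N}$.

By Theorem~\ref{thmDr} and Proposition~\ref{propOp}(i), the dimension of
$W_{H}$ depends only on the rank of $H$.  If it is the same in ranks $r$
and $r+1$, then for $H$ of rank $r$ we have $W_{H}=W_{H+L}$ for all
$L$, and so $W_{H}=W$.  The dimension thus increases strictly until it
reaches $\dim W$.  It follows that $W_{H}=W$ whenever $H$ has rank at
least $N+1$.

Fix a line $L_{0}$, and take $\tilde\psi$ and $\theta$ as in
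Proposition~\ref{propOp}(ii) for $A=L_{0}$.  Put $\chi=\chi_{L_{0}}$ and
\[
\Psi(v_{1},\dotsc,v_{N})=
\bigl(\chi^{j_{1}}\tilde\psi(v_{1}),\dotsc,
\chi^{j_{N}}\tilde\psi(v_{N})\bigr).
\]
We claim that $\Psi(W)$ spans $W$.  The subspace
$H=\theta^{-1}(V/L_{0})$ of $V$ has rank $h-1\geq N+1$, so $W_{H}=W$.
For a line $L'\subset H$, the subgroup $B$ with $B/L_{0}=\theta(L')$ is
a plane in $V$.  By Proposition~\ref{propOp}(ii) and~\eqref{eqEis},
\[
\Psi(c(L'))=c(B)=\sum_{L\subset B}c(L)-pc .
\]
The sum has $p+1$ terms for every $L'$, so the difference of two such
vectors lies in $W$.  Hence $\Psi(W)\subset W$.  Since $\Psi$ preserves
linear independence, the claim follows.

Suppose that $W\neq\Kb^{N}$.  Among the nonzero vectors $a$ with
$a\cdot W=0$, choose one with minimal support, and scale it so that
$a_{i}=1$ for some $i$.  It is the only vector annihilating $W$ with
this support and with $i$-th entry $1$.  As $W$ is $\Gamma$-stable, it
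follows that $a\in K^{N}$.  By the claim, the vector with entries
$\chi^{j_{i}-j_{l}}\tilde\psi(a_{l})$ also annihilates $W$, so it too
equals $a$.

This says that $a_{l}(L_{0})=a_{l}$ when $a_{l}$ is taken in weight
$j_{i}-j_{l}$.  Conjugating by $\Gamma$ gives the same equation for
every line.  By Proposition~\ref{propConst}, each nonzero $a_{l}$ has
$j_{l}=j_{i}$ and lies in $\bQ_{p}$.  Therefore $b=\sum a_{l}c_{l}$ is
homogeneous of weight $j_{i}\geq 1$, and it is nonzero by linear
independence.  But $b(L)=a\cdot c(L)$ does not depend on $L$.  This
contradicts Proposition~\ref{propConst}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmInd}]
Suppose that the $c_{i}$ are algebraically dependent.  Give $Y_{i}$
weight $j_{i}$, and choose a nonzero homogeneous polynomial
$F\in\bQ_{p}[Y_{1},\dotsc,Y_{N}]$ of least weight with $F(c)=0$.  Some
partial derivative of $F$ is nonzero, and by minimality it does not
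vanish at $c$.  Applying the operation $a\mapsto a(H)$, we obtain
\[
F(c(H))=0\qquad\text{and}\qquad\nabla F(c(H))\neq 0
\]
for every subspace $H\subset V$.

In the module of K\"ahler differentials of $\Kb$ over $\bQ_{p}$, take
the span of all the $dc_{i}$ and $dc_{i}(L)$.  Let $\Omega$ be its
quotient by the span of the $dc_{i}$, and let $\Omega_{L}\subset\Omega$
be the span of $dc_{1}(L),\dotsc,dc_{N}(L)$.  Let $\Omega'$ be given by
Lemma~\ref{lemSG} with $r=N$, so that $m=(p^{N}-1)/(p-1)$.  For a
subspace $H\subset V$, put
\[
U_{H}=\Bigl\{a\in\Kb^{N}\Bigm|
\sum_{i}a_{i}\,dc_{i}(L)\in\Omega'\text{ for all }L\subset H\Bigr\}.
\]
As in the previous proof, $\dim U_{H}$ depends only on the rank of $H$,
and it decreases strictly until $U_{H}=U_{V}$.  Since $\dim U_{0}=N$, we
have $U_{H}=U_{V}$ when $H$ has rank $N$.

Let $H$ have rank $N$.  By~\eqref{eqEis},
$c(H)=\sum_{L\subset H}c(L)-(m-1)c$.  Differentiating $F(c(H))=0$
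therefore gives the relation
\[
\sum_{L\subset H}\ \sum_{i}
\frac{\partial F}{\partial Y_{i}}(c(H))\,dc_{i}(L)=0
\]
in $\Omega$.  The term indexed by $L$ lies in $\Omega_{L}$, so by the
choice of $\Omega'$ each term lies in $\Omega'$.  In other words,
$\nabla F(c(H))\in U_{H}=U_{V}$.

Thus $U_{V}$ is nonzero.  Being $\Gamma$-stable, it contains a nonzero
vector $a\in K^{N}$.  Put $y_{L}=a\cdot c(L)\in K_{V}$.  These elements
satisfy $\sigma y_{L}=y_{\sigma L}$, and by Proposition~\ref{propSpan}
they are not all equal.  Their differentials
\[
dy_{L}=\sum_{i}a_{i}\,dc_{i}(L)+\sum_{i}c_{i}(L)\,da_{i}
\]
lie in the sum of the preimage of $\Omega'$ and the span of the
$da_{i}$.  This space has dimension at most $m^{2}N^{2}+2N$.  In
characteristic zero, algebraically independent elements have linearly
independent differentials.  Lemma~\ref{lemTr} now gives
\[
N^{2}p^{2N}-1\leq\lfloor h/2\rfloor-1\leq m^{2}N^{2}+2N .
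\]
Since $m\leq p^{N}-1$ and $N\geq 2$, the right side is at most
$N^{2}p^{2N}-7N^{2}+2N$.  This is a contradiction.
\end{proof}

\section{Proof of Theorems~\ref{thmMU}, \ref{thmMSO},
and~\ref{thmGen}}

We pass from $E_{n}$ ring spectra to Lubin-Tate spectra by a
compactness argument.  We state it for a pair of maps because the next
section needs that form.

\begin{prop}\label{propCompact}
Let $a,a'\in\pi_{d}MU$ and fix $h$.  Suppose that for every $n\geq 1$
there are an $E_{n}$ ring spectrum $R_{n}$ with $K(h)_{*}R_{n}\neq 0$
and maps of $E_{n}$ ring spectra $f_{n},f'_{n}\colon MU\to R_{n}$ with
$f_{n}(a)=f'_{n}(a')$.  Then for some algebraically closed field $k$
there are maps of $E_{\infty}$ ring spectra
$f,f'\colon MU\to E_{h}(k)$ with $f(a)=f'(a')$.
\end{prop}

\begin{proof}
The classes $a$ and $a'$ define two maps to $MU$ from the free $E_{n}$
ring spectrum on $S^{d}$.  Let $P_{n}$ be their pushout in $E_{n}$ ring
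spectra.  By hypothesis $P_{n}$ maps to $R_{n}$, so the unit is nonzero
in $K(h)_{0}P_{n}$.

There are maps of $E_{n}$ ring spectra $P_{n}\to P_{n+1}$ under both
copies of $MU$.  Let $P$ be the colimit.  For each $m$, computing the
colimit over $n\geq m$ makes $P$ an $E_{m}$ ring spectrum with two
$E_{m}$ maps from $MU$.  The forgetful functors preserve filtered
colimits, so these structures are compatible as $m$ varies.  The
$\infty$-category of $E_{\infty}$ ring spectra is the limit of those of
$E_{m}$ ring spectra \cite[5.1.1.5]{Lurie}.  Hence $P$ is an
$E_{\infty}$ ring spectrum with two $E_{\infty}$ maps from $MU$, under
which $a$ and $a'$ have the same image.  The unit is nonzero in
$K(h)_{0}P$ because it is nonzero at every stage, and
Theorem~\ref{thmNull} applies.
\end{proof}

We also need the relation between the $g_{j}$ and Chern numbers.
Identify $\pi_{*}MU\otimes\bQ$ with $H_{*}(BU;\bQ)$ by the Hurewicz and
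Thom isomorphisms.  The exponential of the universal formal group law
becomes $\sum b_{i}z^{i+1}$, where the $b_{i}$ are the standard
generators \cite[Part~II]{Adams}.  The series $\sum b_{i}z^{i}$ is
grouplike, so the coefficients $g_{j}$ of its logarithm are primitive.
The classes $s_{j}$ are also primitive, and
$\langle s_{j},g_{j}\rangle=1$.  Up to nonzero factors, the monomials
in the $g_{j}$ and in the $s_{j}$ are therefore dual bases.

\begin{proof}[Proof of Theorem~\ref{thmGen}]
Write $[M]=F(g_{1},\dotsc,g_{N})$ with $F$ a rational polynomial.  By
hypothesis, $F$ has a nonzero term involving only the $g_{j}$ with $j$
divisible by $p-1$.

If no $n$ has the stated property, then Proposition~\ref{propCompact}
with $a=[M]$ and $a'=0$ gives an $E_{\infty}$ map
$f\colon MU\to E_{h}(k)$ with $f[M]=0$.  Let $J$ be the set of $j\leq N$
with $f(g_{j})\neq 0$.  Since $N<p^{h}$, Theorem~\ref{thmEis} shows that
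$J$ contains every $j\leq N$ divisible by $p-1$.  So $F$ remains nonzero
when the variables outside $J$ are set to zero.  The Eisenstein classes
$f(g_{j})$ for $j\in J$ are nonzero and have distinct degrees.  They are
thus linearly independent, and by Theorem~\ref{thmInd} they are
algebraically independent.  Hence $f[M]\neq 0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmMU} and~\ref{thmMSO}]
For $p=2$ the divisibility condition in Theorem~\ref{thmGen} is empty.
Since $\pi_{*}MU$ is torsion free, Theorem~\ref{thmMU} follows.

For $p=3$ the condition says that some Pontryagin number is nonzero.
The $E_{\infty}$ map $MU\to MSO$ is surjective on rational homotopy
groups, so a nonzero multiple of the oriented class $[M]$ comes from a
stably almost complex manifold.  Applying Theorem~\ref{thmGen} to this
manifold and to the composite $MU\to MSO\to R$ proves
Theorem~\ref{thmMSO}.
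\end{proof}

\begin{proof}[Proof of Corollary~\ref{corParam}]
The images of $g_{p-1},g_{2(p-1)},\dotsc,g_{N(p-1)}$ in
$\pi_{*}R\otimes\bQ$ are algebraically dependent.  If
$K(h)_{*}R\neq 0$, then Theorem~\ref{thmNull} gives an $E_{\infty}$ map
$R\to E_{h}(k)$, and their images there are dependent as well.  Since
$N(p-1)<p^{h}$, this contradicts Theorems~\ref{thmEis}
and~\ref{thmInd}.
\end{proof}

\section{Proof of Theorem~\ref{thmSelf}}

Fix $j$, and write $\phi(g_{j})=F(g_{1},\dotsc,g_{j})$ with $F$ a
rational polynomial.  Take $p=2$ and $h\geq 2(j+1)^{2}4^{j+1}$.  Let
$a\in\pi_{2j}MU$ be a nonzero multiple of $g_{j}$, and let
$a'=\phi(a)$.  Apply Proposition~\ref{propCompact} with $R_{n}=MU$,
with $f_{n}$ an $E_{n}$ lift of $\phi$, and with $f'_{n}$ the identity.
We get $E_{\infty}$ maps $f,f'\colon MU\to E_{h}(k)$ such that
\[
f(g_{j})=F\bigl(f'(g_{1}),\dotsc,f'(g_{j})\bigr).
\]
The $j+1$ Eisenstein classes in this equation are algebraically
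dependent, so by Theorem~\ref{thmInd} they are linearly dependent.  By
Theorem~\ref{thmEis}, the classes $f'(g_{1}),\dotsc,f'(g_{j})$ are
nonzero.  Comparing degrees gives $f(g_{j})=\lambda_{j}f'(g_{j})$ for
some $\lambda_{j}\in\bQ_{2}$.  The $f'(g_{i})$ are algebraically
independent, again by Theorem~\ref{thmInd}, so $F=\lambda_{j}Y_{j}$.
Thus $\phi(g_{j})=\lambda_{j}g_{j}$.  The number $\lambda_{j}$ is an
integer because it gives the action of $\phi$ on the indecomposables of
$\pi_{*}MU$ in degree $2j$, which are infinite cyclic.

Now suppose that $\phi$ is an equivalence, so that each
$\lambda_{j}=\pm 1$.  We determine the signs using Steenrod operations
at the prime $3$.  Since the $g_{j}$ are primitive, $\phi$ induces a map
of Hopf algebras on $H_{*}(BU;\bQ)$.  Dually, writing $U$ for the Thom
class, we have $\phi^{*}(yU)=\Phi(y)U$ for a ring endomorphism $\Phi$ of
$H^{*}(BU;\bZ)$ with $\Phi(s_{j})=\lambda_{j}s_{j}$.

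Modulo $3$, the total reduced power of $U$ is $(1+s_{2}+\dotsb)U$.  As
$\phi^{*}$ commutes with the reduced powers, $\Phi$ fixes the unit
$1+s_{2}+\dotsb$, and hence $\Phi$ also commutes with the reduced
powers.  Each $s_{j}$ is nonzero modulo $3$, and
$P^{1}s_{j}=js_{j+2}$ and $P^{j}s_{j}=s_{3j}$.  We conclude that
\[
\lambda_{2}=1,\qquad\lambda_{3j}=\lambda_{j},\qquad
\lambda_{j+2}=\lambda_{j}\quad\text{if }3\nmid j .
\]
For $j\geq 3$, let $3j'$ be the first of $j$, $j+2$, $j+4$ that is
divisible by $3$.  Then $\lambda_{j}=\lambda_{j'}$, and $j'$ is smaller
than $j$ and has the same parity.  By induction, $\lambda_{j}=1$ for
even $j$ and $\lambda_{j}=\lambda_{1}$ for odd $j$.

So $\phi$ acts on $\pi_{2j}MU$ as $\lambda_{1}^{j}$, as does the
identity when $\lambda_{1}=1$ and complex conjugation when
$\lambda_{1}=-1$.  A map of ring spectra $MU\to MU$ is determined by the
corresponding coordinate \cite[Part~II]{Adams}.  Since $\pi_{*}MU$ is
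torsion free, that coordinate is determined by its formal group law,
and hence by the effect of the map on homotopy groups.  This completes
the proof of Theorem~\ref{thmSelf}.

\section{Proofs for Section~\ref{secInd}}\label{secProofs}

It remains to prove Lemmas~\ref{lemSG} and~\ref{lemTr}.  For the first,
we use the quiver with a central vertex and one arrow into it for each
line $L$.  A representation $X$ consists of finite dimensional vector
spaces $X_{0}$ and $X_{L}$ and linear maps $X_{L}\to X_{0}$.  The slope
of a nonzero representation is
\[
\mu(X)=\frac{\sum_{L}\dim X_{L}}{\dim X_{0}+\sum_{L}\dim X_{L}}.
\]
A representation is \emph{stable} if all of its nonzero proper
subrepresentations have smaller slope.  It is \emph{polystable} if it is
a direct sum of stable representations of the same slope.

We use two standard facts.  First, every representation has a canonical
increasing filtration whose successive quotients are polystable and have
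weakly decreasing slopes.  One obtains it from the Harder-Narasimhan
filtration \cite{Reineke} by refining each semistable quotient by its
socle filtration among semistable representations of that slope.  The
second fact is the following case of King's form of the Kempf-Ness
theorem.

\begin{thm}[King {\cite[\S6]{King}}]\label{thmKing}
Let $X$ be a polystable complex representation whose maps
$X_{L}\to X_{0}$ are injective.  There is a Hermitian metric on $X_{0}$
for which the sum of the orthogonal projections onto the $X_{L}$ is a
scalar.
\end{thm}

\begin{prop}\label{propDirect}
Let $r$ and $m$ be as in Lemma~\ref{lemSG}.  Let $X$ be a polystable
representation over $\Kb$ with injective maps, with $\dim X_{0}=d$, and
with $\dim X_{L}=e$ for all $L$.  If $d>m^{2}e^{2}$, then
$\bigoplus_{L\subset H}X_{L}\to X_{0}$ is injective for some $H$ of
rank $r$.
\end{prop}

\begin{proof}
The representation and its decomposition into stable summands are
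defined over a countable algebraically closed subfield of $\Kb$, which
embeds in $\bC$.  Stability is unaffected by extensions of
algebraically closed fields, and so is the conclusion.  We may
therefore work over $\bC$.

Let $q$ be the number of lines in $V$, and let $P_{L}$ be the
projections of Theorem~\ref{thmKing}.  Taking traces shows that
$\sum P_{L}=qe/d$.  Since $e\leq d$,
\[
\sum_{L\neq L'}\tr(P_{L}P_{L'})=\frac{q^{2}e^{2}}{d}-qe
\leq q(q-1)\frac{e^{2}}{d}.
\]
Every pair of distinct lines lies in the same number of subspaces of
rank $r$, and each such subspace contains $m$ lines.  Averaging, we find
an $H$ of rank $r$ with
\[
\sum_{L\neq L'\subset H}\tr(P_{L}P_{L'})\leq m(m-1)\frac{e^{2}}{d}<1 .
\]
Choose an orthonormal basis of each $X_{L}$ with $L\subset H$.  The Gram
matrix of all these vectors has the form $I+Z$, and the sum just
displayed is the square of the Hilbert-Schmidt norm of $Z$.  So the Gram
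matrix is invertible and the vectors are linearly independent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemSG}]
Regard the inclusions $\Omega_{L}\to\Omega$ as a representation $X$.
Let $X^{1},X^{2},\dotsc$ be the successive quotients of its canonical
filtration.  The group $\Gamma$ permutes the subrepresentations of $X$
and preserves slopes, so it preserves the filtration.  In particular,
$e_{i}=\dim X^{i}_{L}$ does not depend on $L$.  We have
$\sum e_{i}\leq N$.  Put $d_{i}=\dim X^{i}_{0}$.

Since $X^{1}$ is a subrepresentation of $X$, its maps are injective and
its slope is less than $1$.  So every $X^{i}$ has slope less than $1$.
The maps of $X^{i}$ are then injective, because a nonzero kernel would
be a subrepresentation of slope $1$.

The ratios $e_{i}/d_{i}$ decrease weakly, so the indices $i$ with
$d_{i}\leq m^{2}Ne_{i}$ form an initial segment.  Let $X'\subset X$ be
the corresponding stage of the filtration, and put $\Omega'=X'_{0}$.
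This subspace is $\Gamma$-stable and has dimension at most $m^{2}N^{2}$.

Each remaining $i$ has $d_{i}>m^{2}e_{i}^{2}$.  By
Proposition~\ref{propDirect}, the map
$\bigoplus_{L\subset H}X^{i}_{L}\to X^{i}_{0}$ is injective for some $H$
of rank $r$.  Since $\Gamma$ is transitive on these subspaces, it is
injective for all of them.  A filtered map that is injective on the
associated graded is injective, so
$\bigoplus_{L\subset H}(X/X')_{L}\to\Omega/\Omega'$ is injective for
every $H$ of rank $r$.  This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemTr}]
Put $r=\lfloor h/2\rfloor$.  The group $GL(V)$ has a subgroup
$C\cong(\bZ/\ell)^{r}$, for a prime $\ell\neq p$, that meets the center
trivially.  For odd $p$, take $\ell=2$ and the diagonal matrices with
signs in the first $r$ places and $1$ elsewhere.  For $p=2$, take
$\ell=3$ and block diagonal matrices built from
$\bF_{4}^{\times}\subset GL_{2}(\bF_{2})$.  The $\ell$-th roots of
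unity lie in $W(k)$ and so are fixed by $GL(V)$.

Let $K'\subset K_{V}$ be the field generated over $\bQ_{p}$ by the
$y_{L}$ and the $\ell$-th roots of unity.  It is stable under $GL(V)$.
The kernel of the action does not contain $SL(V)$, because $SL(V)$ is
transitive on lines and the $y_{L}$ are not all equal.  For $h\geq 3$, a
normal subgroup of $GL(V)$ that does not contain $SL(V)$ is central.
Hence $C$ acts faithfully on $K'$.  By Kummer theory, every character of
$C$ occurs on an eigenvector in $K'$.

The maximal ideal of $D_{V}$ is the direct sum of its $C$-eigenspaces.
By Theorem~\ref{thmDr}, we can therefore choose a regular system of
parameters $t_{1},\dotsc,t_{h}$ consisting of eigenvectors, say with
characters $\xi_{1},\dotsc,\xi_{h}$.  The chain of primes
$(t_{1})\subset(t_{1},t_{2})\subset\dotsb$ defines a $C$-invariant
valuation
\[
\nu\colon K_{V}^{\times}\longrightarrow\bZ^{h}
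\]
for which the $\nu(t_{i})$ are the standard basis.  Its residue field is
$k$, on which $C$ acts trivially.  Any $b\in K_{V}^{\times}$ is the
product of the monomial $\prod t_{i}^{\nu_{i}(b)}$ and an element of
valuation zero.  So for $\sigma\in C$, the residue of $\sigma(b)/b$ is
$\prod\xi_{i}(\sigma)^{\nu_{i}(b)}$.  If $b$ is an eigenvector, its
character is therefore $\prod\xi_{i}^{\nu_{i}(b)}$.

It follows that the subgroup $\nu(K'^{\times})$ of $\bZ^{h}$ surjects
onto the character group of $C$, and so it has rank at least $r$.  The
subgroup $\nu(\bQ_{p}^{\times})$ is generated by $\nu(p)$.  We can thus
choose $b_{1},\dotsc,b_{r-1}\in K'$ whose values, together with
$\nu(p)$, are linearly independent.  The terms of a nonzero polynomial
in the $b_{i}$ with coefficients in $\bQ_{p}$ then have distinct
values, so their sum is nonzero.  Hence $K'$ has transcendence degree at
least $r-1$ over $\bQ_{p}$.  Since $K'$ is algebraic over the field
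generated by the $y_{L}$, the lemma follows.
\end{proof}

\end{document}
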